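\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\jn}{\langle n\rangle}

\title[The sharp threshold for stable blowup]{The sharp regularity threshold for stable ODE-blowup under random perturbations}
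\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study random perturbations of the ODE-blowup for the focusing quintic wave equation in three dimensions. For the randomization over frequency annuli, we prove stability in $H^s\times H^{s-1}$ for all $s>1/2$, without any symmetry assumption, and we show that stability fails at $s=1/2$. The previous result required $s>7/10$ and radial data. The proofs are based on reversed Strichartz estimates, the explicit Green function of the linearized equation, and a comparison principle.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns singularity formation for real-valued solutions of
\begin{equation}\label{nlw}
\begin{cases}
-\partial_t^2u+\Delta u=-u^5,\qquad (t,x)\in[0,\infty)\times\R^3,\\
(u,\partial_tu)|_{t=0}=(u_1,u_2)\in\cH^s:=H^s(\R^3)\times H^{s-1}(\R^3).
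\end{cases}
\end{equation}
The scaling $u\mapsto\lambda^{1/2}u(\lambda t,\lambda x)$ leaves both the equation and its energy invariant, so the critical regularity is $s=1$. The simplest singular solution is the \emph{ODE-blowup}
\[
u^{(T)}(t,x)=\kappa(T-t)^{-\frac12},\qquad \kappa=(3/4)^{\frac14}.
\]
Translations and Lorentz boosts turn it into the family
\begin{equation}\label{family}
U_{T,\beta,x_0}(t,x)=\kappa(1-|\beta|^2)^{\frac14}\big(T-t+\beta\cdot(x-x_0)\big)^{-\frac12},\qquad|\beta|<1.
\end{equation}
By finite speed of propagation, its stability can be studied in the cones
\[
\cC(T,x_0):=\{(t,x)\colon 0\le t<T-|x-x_0|\}.
\]

Donninger \cite{Don} proved stability under small radial perturbations in $\cH^1$; see \cite{DR,Wal} for higher dimensions. Without symmetry, Donninger and Sch\"orkhuber \cite{DS} proved stability of the family \eqref{family} in $\cH^2$, and Ostermann \cite{Ost} extended this to all dimensions and powers. These results describe the solution in a cone around one blowup point. The regularity of the whole blowup surface was studied by Caffarelli and Friedman \cite{CF} under sign conditions, by Nouaili \cite{Nou} in one dimension, and by Merle and Zaag \cite{MZ} for subconformal powers. Recently, Kadar and Li \cite{KL} proved its stability for all powers under perturbations of high regularity.

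Since the work of Bourgain \cite{Bou} and Burq and Tzvetkov \cite{BT}, it has been known that randomizing the data can give access to regularities below the critical one. For the defocusing version of \eqref{nlw}, we mention \cite{Bri1,OP}. In the focusing case, Kenig and Mendelson \cite{KM} treated random radial perturbations of the ground state. The closest work to ours is that of Bringmann \cite{Bri2}. He proved that the ODE-blowup is stable, with high probability, under random \emph{radial} perturbations of regularity $s>7/10$. To our knowledge, this has not been improved. We remove the symmetry assumption and determine the optimal range of $s$.

We use the randomization of \cite{Bri1,Bri2}, which also makes sense for nonradial functions.

\begin{definition}[Annular randomization]\label{def:random}
Let $\Pi_n=1_{[n,n+1)}(|\nabla|)$ and let $(X_n)_{n\ge0}$ be independent standard real Gaussians. For a real-valued $f\in H^s(\R^3)$, set $f^\omega=\sum_{n\ge0}X_n(\omega)\Pi_nf$.
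\end{definition}

Given $(f_1,f_2)\in\cH^s$, we consider \eqref{nlw} with the data
\begin{equation}\label{data}
(u_1,u_2)=\big(u^{(1)}(0)+f_1^\omega,\ \partial_tu^{(1)}(0)+f_2^\omega\big).
\end{equation}
The \emph{$n$-th truncated problem} is obtained by keeping only the first $n$ terms in the series for $f_1^\omega$ and $f_2^\omega$. Its data are smooth. Solutions are measured in the reversed norms $L^p_xL^\infty_t$, in which the supremum in time is taken first.

\begin{definition}[Solutions]\label{def:solution}
Let $\cD$ be a union of cones and let $u_\lin$ be the free wave with data $(u_1,u_2)$. A solution of \eqref{nlw} in $\cD$ is a function $u$ which belongs to $L^6_xL^\infty_t$ on every compact subset of $\cD$ and satisfies, almost everywhere,
\[
u=u_\lin+I(u^5),\qquad IF(t,x):=\frac1{4\pi}\int_{|x-x'|<t}\frac{F(t-|x-x'|,x')}{|x-x'|}\dd x'.
\]
\end{definition}

This scale-invariant class contains the classical solutions and, by the estimates of Beceanu and Goldberg \cite{BG}, the usual finite-energy Strichartz solutions. Solutions in it are unique (Lemma \ref{lem:comparison}).

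\begin{theorem}[Stability for $s>1/2$]\label{thm:main}
Let $s>1/2$, $0<\alpha<\min(s-\frac12,\frac12)$, and $p=6/(1-2\alpha)$. There are $c,\delta_0>0$, depending only on $s$ and $\alpha$, with the following property. Let $(f_1,f_2)\in\cH^s$ and $0<\delta\le\delta_0$. With probability at least
\[
1-c^{-1}\exp\big(-c\delta^2\|(f_1,f_2)\|_{\cH^s}^{-2}\big),
\]
there are a function $T\colon\R^3\to\R$ with $\|T-1\|_{C^{1,\alpha}}\le\delta$ and a unique solution $u$ of \eqref{nlw}, \eqref{data} in $\cD=\{0\le t<T(x)\}$ such that the following holds. For $x_0\in\R^3$, write $\cC_{x_0}=\cC(T(x_0),x_0)$ and $U_{x_0}=U_{T(x_0),\nabla T(x_0),x_0}$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=1cm]
\item For every $x_0\in\R^3$,
\begin{equation}\label{mainbound}
\big\|(T(x_0)-t)^{-\frac34}(u-U_{x_0})\big\|_{L^2_tL^4_x(\cC_{x_0})}+\|u-U_{x_0}\|_{L^p_xL^\infty_t(\cC_{x_0})}\lesssim\delta.
\end{equation}
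\item If $s\ge7/10$, then also $\|u-U_{x_0}\|_{L^5_tL^{10}_x(\cC_{x_0})}\lesssim\delta$ for every $x_0$.
\item If $f_1$ and $f_2$ are radial, then $\nabla T(0)=0$, so that $U_0=u^{(T(0))}$.
\item For every $n$, the $n$-th truncated problem has a smooth solution $u_n$ in $\{0\le t<T_n(x)\}$ with $\|T_n-1\|_{C^{1,\alpha}}\le\delta$. Moreover, $T_n\to T$ in $C^1_{\mathrm{loc}}(\R^3)$ and $u_n\to u$ in $L^p_{\mathrm{loc}}(\cD)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The profile $U_{x_0}$ itself has infinite norm in each of the three spaces in (i) and (ii). It therefore gives the leading behavior of $u$ at the point $(T(x_0),x_0)$. For radial data, $s>7/10$, and $x_0=0$, parts (i)--(iii) recover the main theorem of \cite{Bri2}.
\end{remark}

Our second result shows that neither threshold can be lowered, even for radial and arbitrarily small perturbations. Let $L_n$ be the supremum of all $T$ such that the $n$-th truncated problem has a smooth solution in $\cC(T,0)$. On the event in Theorem \ref{thm:main}, we have $L_n\ge1-\delta$ for all $n$.

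\begin{theorem}[Optimality]\label{thm:sharp}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=1cm]
\item There is a radial $g\in H^{1/2}(\R^3)$ such that the following holds for $(f_1,f_2)=(\mu g,0)$ and every $\mu\ne0$. The lifespans $L_n$ converge to zero in probability. Almost surely, \eqref{nlw}, \eqref{data} has no solution in any cone $\cC(T,0)$ with $T>0$.
\item There is a radial $g\in\bigcap_{s<7/10}H^s(\R^3)$ such that the following holds for $(f_1,f_2)=(\mu g,0)$ and every $\mu\ne0$. Almost surely, no solution of \eqref{nlw}, \eqref{data} belongs to $L^5_tL^{10}_x(\cC(T,0))$ for any $T>0$.
\end{enumerate}
\end{theorem}

Thus the ODE-blowup is stable under the annular randomization in $\cH^s$ if and only if $s>1/2$. The value $7/10$ is the threshold for the norm $L^5_tL^{10}_x$.

\begin{remark}
Apart from one estimate on the free wave, the proof of Theorem \ref{thm:main} is deterministic. It also gives \eqref{mainbound}, for suitable $p>6$, for small nonradial \emph{deterministic} perturbations in $\cH^\sigma$ with $\sigma>1$, a range suggested in \cite{DS}. It applies as well to the Wiener randomization with $s>0$. See Remark \ref{rem:other}. We make no claim about nonradial deterministic perturbations at $\sigma=1$.
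\end{remark}

The paper is organized as follows. Section \ref{sec:prelim} contains a comparison principle and a lemma on Gaussian measures. In Section \ref{sec:linear}, we write down the Green function of the linearized equation and subtract its four symmetry modes. The remainder obeys a pointwise bound, which replaces the semigroup and Strichartz theory in similarity coordinates used in \cite{Bri2,Don}. In Section \ref{sec:prob}, we show that the random free wave lies in $L^p_xL^\infty_t$ for some $p>6$ when $s>1/2$. Section \ref{sec:nonlinear} contains the proof of Theorem \ref{thm:main}. It follows the two-step scheme of \cite{Bri2,Don,DS}, with the parameters selected by Brouwer's theorem as in \cite{Ost}. Theorem \ref{thm:sharp} is proved in Section \ref{sec:sharp}.

\section{Notation and Preliminaries}\label{sec:prelim}

We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on the exponents $s,p$, and $A\sim B$ if $A\lesssim B\lesssim A$. We set $\jn=(1+n^2)^{1/2}$. Points of space-time are denoted by $z=(t,x)$. Functions on a subset of space-time are extended by zero.

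\subsection{Reversed norms and positivity}
Let $F^*(x)=\operatorname{ess\,sup}_t|F(t,x)|$, so that $\|F\|_{L^p_xL^\infty_t}=\|F^*\|_{L^p}$. The Duhamel operator $I$ preserves positivity and satisfies
\begin{equation}\label{newton}
(IF)^*\le(4\pi|x|)^{-1}*F^*.
\end{equation}
By the Hardy--Littlewood--Sobolev inequality, it maps $L^{6/5}_xL^\infty_t$ to $L^6_xL^\infty_t$. The use of this estimate for the quintic equation is due to \cite{BG}. Comparison arguments based on the positivity of $I$ go back at least to John \cite{John}; see also \cite{BS}. We need the following version.

\begin{lemma}[Comparison and uniqueness]\label{lem:comparison}
Let $u,\tilde u$ be solutions in a cone $\cC$ and suppose that $h:=\tilde u_\lin-u_\lin\ge0$ in $\cC$. Then $w=\tilde u-u$ satisfies
\begin{equation}\label{supersol}
w\ge0\qquad\text{and}\qquad w\ge h+\tfrac1{16}I(w^5).
\end{equation}
If $h=0$, then $u=\tilde u$.
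\end{lemma}

\begin{proof}
After shrinking the cone, we may assume $u,\tilde u\in L^6_xL^\infty_t(\cC)$. We have $w=h+I(bw)$, where $b=\sum_{k=0}^4\tilde u^ku^{4-k}\ge0$ and $b^*\in L^{3/2}$. For $\lambda>0$,
\[
(e^{-\lambda t}I(bw))^*\le\frac{e^{-\lambda|x|}}{4\pi|x|}*\big(b^*\,(e^{-\lambda t}w)^*\big).
\]
Write $b^*=b_1+b_2$ with $b_1$ bounded and $b_2$ small in $L^{3/2}$. With respect to $\|e^{-\lambda t}w\|_{L^6_xL^\infty_t}$, the operator $w\mapsto I(bw)$ has norm $\lesssim\lambda^{-2}\|b_1\|_{L^\infty}+\|b_2\|_{L^{3/2}}$, which can be made less than one. Hence $w$ is given by the Neumann series applied to $h$. All terms are nonnegative, and they vanish if $h=0$. Finally, $(u+w)^5-u^5\ge w^5/16$ for $w\ge0$, since the left side is minimal at $u=-w/2$.
\end{proof}

The intersection of two cones is a union of cones. So two solutions with the same data agree wherever both are defined.

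\subsection{Fourier analysis}
We use the Stein--Tomas theorem \cite[Chapter IX]{Stein}. After rescaling, it states that for $4\le p\le\infty$ and $\nu>0$,
\begin{equation}\label{ST}
\Big\|\int_{S^2}e^{i\nu x\cdot\theta}g(\theta)\dd\theta\Big\|_{L^p_x(\R^3)}\lesssim\nu^{-\frac3p}\|g\|_{L^2(S^2)}.
\end{equation}
In Theorem \ref{thm:sharp}(ii), we also use the Strichartz estimate $\|IF\|_{L^5_tL^{10}_x}\lesssim\|F\|_{L^1_tL^2_x}$; see \cite{Sogge}.

\subsection{Probability theory}
Let $B$ be an iterated Lebesgue space with all exponents in $[2,\infty)$. The inequalities of Khintchine and Minkowski give
\begin{equation}\label{khintchine}
\Big\|\sum_nX_nw_n\Big\|_{L^r_\omega B}\lesssim_B\sqrt r\,\Big(\sum_n\|w_n\|_B^2\Big)^{\frac12},\qquad r\ge1.
\end{equation}
If $\|Y\|_{L^r_\omega}\le A\sqrt r$ for all $r\ge1$, then Chebyshev's inequality gives $\PP(|Y|>\lambda)\lesssim\exp(-c\lambda^2/A^2)$.

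The next lemma is a Gaussian analogue of the antichain argument of Sperner and Erd\H{o}s \cite{Erd}. We regard $X=(X_n)_{n\ge0}$ as a random sequence and $\R^N$ as the space of sequences vanishing for $n\ge N$.

\begin{lemma}[Gaussian antichains]\label{lem:antichain}
Let $v$ be a bounded random vector in $\R^N$, let $v'$ be an independent copy, and set $\eta^2=\E e^{\langle v,v'\rangle}-1$. Let $\cA$ be a Borel set of sequences, no two of which differ by a nonempty finite sum of values of $v$. Then, for every integer $m\ge1$,
\[
\PP(X\in\cA)\le\frac1{m+1}+m\eta.
\]
\end{lemma}

\begin{proof}
Take $v$ independent of $X$. The law of $X+v$ has density $\rho=\E_v\exp(\langle v,X\rangle-|v|^2/2)$ with respect to the law of $X$, and $\E\rho^2=\E e^{\langle v,v'\rangle}$. So the two laws differ on any Borel set by at most $\|\rho-1\|_{L^2}=\eta$. Let $v_1,\dots,v_m$ be independent copies of $v$ and $X^{(k)}=X+v_1+\dots+v_k$. Conditioning on $v_1,\dots,v_{k-1}$ gives $\PP(X^{(k)}\in\cA)\ge\PP(X^{(k-1)}\in\cA)-\eta$. The $m+1$ events $\{X^{(k)}\in\cA\}$, $0\le k\le m$, are disjoint, and each has probability at least $\PP(X\in\cA)-m\eta$.
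\end{proof}

\section{Lorentz boosts, the linearized problem, and the Duhamel integral}\label{sec:linear}

In this section, $x_0=0$ and $a=(T-1,\beta)\in\R^4$ satisfies $|a|\le1/8$. We write $\cC=\cC(T,0)$ and $U=U_{T,\beta,0}$. All constants are uniform in $a$.

\subsection{Perturbing around the boosted ODE-blowup}
Set
\[
\tau=T-t,\qquad d=\tau-|x|,\qquad q=\tau^2-|x|^2,\qquad\gamma=(1-|\beta|^2)^{-\frac12}.
\]
The Lorentz boost of $(\tau,x)$ with velocity $\beta$ is
\[
\ell=\gamma(\tau+\beta\cdot x),\qquad y=x+\gamma\tau\beta+\frac{\gamma^2}{1+\gamma}(\beta\cdot x)\beta.
\]
In $\cC$, we have $\ell\sim\tau$, $|y|<\ell$, and $q=\ell^2-|y|^2\sim\tau d$. The same quantities at a point $z'$ carry a prime. We have $U=\kappa\ell^{-1/2}$, and the linearized operator is $\partial_t^2-\Delta-V$ with $V=5U^4=\frac{15}4\ell^{-2}$. It annihilates the four symmetry modes
\[
\mathbf e=(e_0,\dots,e_3)=\ell^{-\frac32}(1,y_1,y_2,y_3).
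\]

For a smooth function $w$ on $\cC$, let $S[w]$ be the free wave with the same data at $t=0$. Then
\begin{equation}\label{modes}
U=S[U]+I(U^5),\qquad\mathbf e=S[\mathbf e]+I(V\mathbf e).
\end{equation}
Define $R_a=u^{(1)}-U-\frac\kappa2a\cdot\mathbf e$. It is smooth in $(a,t,x)$ for $|t|\le1/4$ and $|x|\le2$. Since $\partial_aU=-\frac\kappa2\mathbf e$ at $a=0$, it vanishes to second order at $a=0$. Kirchhoff's formula gives
\begin{equation}\label{Ra}
\|S[R_a]\|_{L^\infty(\cC)}\lesssim|a|^2.
\end{equation}

Let $f$ be the free evolution of the perturbation of the data. As in \cite{Bou,Bri2,DD}, we treat $f$ as a known function. By \eqref{modes}, $u=U+\phi$ satisfies the integral equation of Definition \ref{def:solution} if and only if
\begin{equation}\label{phi}
\phi=h+\tfrac\kappa2a\cdot S[\mathbf e]+I\big(V\phi+N(\phi)\big),
\end{equation}
where
\[
h=f+S[R_a],\qquad N(\phi)=(U+\phi)^5-U^5-5U^4\phi.
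\]

\subsection{The linearized problem}
The linearized equation is of Euler--Poisson--Darboux type. Its Green function is classical and is also known from the Klein--Gordon equation on de Sitter space; see \cite{YG}. We include a short derivation.

Let $\cP$ be the Legendre function of degree $3/2$, that is, the smooth solution on $(-1,\infty)$ of
\[
(Z^2-1)\cP''+2Z\cP'=\tfrac{15}4\cP,\qquad\cP(1)=1.
\]
The equation is even in $Z$ and has a regular singularity at infinity, where the solutions behave like $Z^{3/2}$ and $Z^{-5/2}$. By the Frobenius method, $\cP=Z^{3/2}A(Z^{-2})+Z^{-5/2}B(Z^{-2})\log Z$ for large $Z$, with $A,B$ analytic near zero. Therefore
\begin{equation}\label{legendre}
\frac1{4\pi}\cP'(Z)=c_0(2Z)^{\frac12}+O(Z^{-\frac32}),\qquad Z\ge1.
\end{equation}
One has $c_0=\pi^{-2}$, but the value plays no role. For $z,z'\in\cC$, define
\begin{equation}\label{H}
Z=1+\frac{(t-t')^2-|x-x'|^2}{2\ell\ell'}=\frac{q'+2y\cdot y'+q}{2\ell\ell'},\qquad
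H(z,z')=\frac{\cP'(Z)}{4\pi\ell\ell'}\,1_{\{t-t'>|x-x'|\}}.
\end{equation}
We use the same letter for a kernel and for its integral operator on $\cC$.

\begin{lemma}[The Green function]\label{lem:green}
For $F\in L^1(\cC)$, the function $GF=IF+HF$ satisfies $GF=I(F+V\,GF)$ in $\cC$.
\end{lemma}

\begin{proof}
Let $E_0$ be the forward fundamental solution of $\partial_t^2-\Delta$. Fix $z'\in\cC$ and consider the measure $E=E_0(\cdot-z')+H(\cdot,z')$ on $\{\ell>0\}$. It suffices to prove
\begin{equation}\label{greenid}
E=E_0(\cdot-z')+E_0*(VE),
\end{equation}
and then to integrate against $F(z')\dd z'$. This is permitted because $H$ is bounded when $z$ stays in a compact subset of $\cC$. The identity \eqref{greenid} is Lorentz invariant, so we may assume $\beta=0$ and $\ell=\tau$.

Put $r=|x-x'|$, $\rho=t-t'$, and $R(t,r)=\cP(Z)$, where now $Z=(\tau^2+\tau'^2-r^2)/(2\tau\tau')$. Direct differentiation gives
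\[
Z_t^2-Z_r^2=\tau^{-2}(Z^2-1),\qquad Z_{tt}-Z_{rr}=2\tau^{-2}Z.
\]
Hence $R_{tt}-R_{rr}=VR$. On $r=\rho$ we have $R=1$, and thus $R_t+R_r=0$. Since $H=-(4\pi r)^{-1}R_r$ for $r<\rho$, the integral of $e^{-i\xi\cdot(x-x')}$ against $E(t,\cdot)$ equals
\[
m(t):=\frac{\sin\nu\rho}\nu-\int_0^\rho R_r\frac{\sin\nu r}\nu\dd r=\int_0^\rho R\cos\nu r\dd r,\qquad\nu=|\xi|.
\]
We have $m(t')=0$ and $m'(t')=1$. Differentiating twice and integrating by parts in $r$, we find
\[
m''+\nu^2m=Vm+(R_t+R_r)(t,\rho)\cos\nu\rho=Vm.
\]
Duhamel's formula for this ODE is the Fourier transform of \eqref{greenid}.
\end{proof}

Near the vertex of the cone, $H$ is approximated by the kernel of rank four
\[
M(z,z')=c_0(\ell\ell')^{-\frac32}\big(q'^{\frac12}+y\cdot y'\,q'^{-\frac12}\big).
\]
Its operator is $MF=\Lambda(F)\cdot\mathbf e$, where
\begin{equation}\label{Lambda}
\Lambda(F)=c_0\int_\cC\ell^{-\frac32}\big(q^{\frac12},\,y\,q^{-\frac12}\big)F\dd z\in\R^4.
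\end{equation}

\begin{lemma}[Kernel estimate]\label{lem:kernel}
For all $z,z'\in\cC$,
\[
|H(z,z')-M(z,z')|\lesssim\tau^{-\frac12}\tau'^{-1}d'^{-\frac12}\min(1,\tau/d').
\]
\end{lemma}

\begin{proof}
Let $C_0$ be a large absolute constant. Suppose first that $d'\le C_0\tau$. On the support of $H$, we have $\tau\le\tau'$, and \eqref{H} gives $1\le Z\lesssim1$. Thus $|H|\lesssim(\tau\tau')^{-1}$. Moreover,
\[
|M|\lesssim\tau^{-\frac32}\tau'^{-1}d'^{\frac12}+\tau^{-\frac12}\tau'^{-1}d'^{-\frac12}.
\]
Both $H$ and $M$ therefore satisfy the claimed bound.

Now suppose that $d'>C_0\tau$. Then $t-t'-|x-x'|\ge d'-2\tau>0$, so the indicator in \eqref{H} equals one. Write $2\ell\ell'Z=q'(1+\vartheta)$ with $\vartheta=(2y\cdot y'+q)/q'$. We have $|\vartheta|\lesssim\tau/d'$, so $|\vartheta|\le1/2$ and $Z\sim d'/\tau$. Since $q/q'\lesssim\tau^2/d'^2$,
\[
(1+\vartheta)^{\frac12}=1+y\cdot y'/q'+O(\tau^2/d'^2).
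\]
Inserting this into \eqref{legendre}, we obtain
\[
|H-M|\lesssim(\tau\tau')^{-\frac32}(\tau'd')^{\frac12}(\tau/d')^2+(\tau\tau')^{-1}(\tau/d')^{\frac32}\sim\tau^{\frac12}\tau'^{-1}d'^{-\frac32}.\qedhere
\]
\end{proof}

\subsection{The modified Duhamel integral}
Let $\cG=I+H-M$. By Lemma \ref{lem:green} and \eqref{modes},
\[
\cG F=I(F+V\cG F)-\Lambda(F)\cdot S[\mathbf e].
\]
It follows that $\phi$ solves \eqref{phi} as soon as
\begin{align}
\phi&=h+\cG F,\qquad F=Vh+N(\phi),\label{step1}\\
0&=\tfrac\kappa2a+\Lambda(F).\label{step2}
\end{align}
We will solve \eqref{step1} for each small $a$ and then choose $a$ to satisfy \eqref{step2}. Fix $6<p<\infty$, let $\cX=L^p_xL^\infty_t(\cC)$, and define
\[
\|F\|_\cN=\inf\big\{\|g_1\|_{L^p}+\|g_2\|_{L^{p/5}}\colon|F(t,x)|\le\tau^{-2}g_1(x)+g_2(x)\text{ a.e. in }\cC\big\}.
\]
Since $\tau>|x|$ in $\cC$, this norm controls the $L^1(\cC)$-norm.

\begin{proposition}[Linear estimates]\label{prop:linear}
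We have
\begin{equation}\label{linear}
\|\cG F\|_\cX+|\Lambda(F)|\lesssim\|F\|_\cN.
\end{equation}
If $p>15/2$, then also $|\cG F|\lesssim\tau^{-3/p}\|F\|_\cN$ in $\cC$. For $T=1$ and fixed $F\in\cN$, both $\cG F\in\cX$ and $\Lambda(F)$ depend continuously on $\beta$.
\end{proposition}

\begin{proof}
Let $|F|\le\tau^{-2}g_1+g_2$, with $g_1,g_2\ge0$ supported in $\{|x|\le2\}$. For $r>0$,
\[
\tau^{-\frac12}\int_0^\infty(r+d')^{-1}d'^{-\frac12}\min(1,\tau/d')\dd d'\lesssim k(\tau,r):=\min\big(r^{-1},(\tau r)^{-\frac12}\big).
\]
In the integral defining $IF(z)$, we have $\tau'\ge\max(\tau,|x'|)$. Together with Lemma \ref{lem:kernel}, this gives
\begin{equation}\label{majorant}
|\cG F(z)|\lesssim\int\frac{(\tau+|x'|)^{-2}g_1(x')+g_2(x')}{|x-x'|}\dd x'+\int k(\tau,|x'|)\Big(\frac{g_1(x')}{|x'|^2}+g_2(x')\Big)\dd x'.
\end{equation}
The right side decreases in $\tau$. To bound $(\cG F)^*(x)$, we may therefore replace $\tau$ by $|x|$.

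The function $g_1$ is then integrated against a kernel bounded by
\[
J(x,x')=\big(|x-x'|^{-1}+k(|x|,|x'|)\big)|x'|^{-2}.
\]
This kernel is rotation invariant and homogeneous of degree $-3$. With $p'$ the dual exponent of $p$, we have
\[
\int J(x,x')|x'|^{-\frac3p}\dd x'=C|x|^{-\frac3p},\qquad\int J(x,x')|x|^{-\frac3{p'}}\dd x=C'|x'|^{-\frac3{p'}}.
\]
Both integrals converge because $3/p<1/2$; this condition is needed as $x'\to0$ in the first and as $x\to\infty$ in the second. By Schur's test, $J$ is bounded on $L^p$.

For $g_2$, note that $|x|^{-1}\in L^\rho_{\mathrm{loc}}$ for $1/\rho=1-4/p>1/3$. Young's inequality bounds the first integral in $L^p(\{|x|\le2\})$. For the second, choose $\max(0,15/p-2)<\theta<3/p$, which is possible since $p>6$. Then $k(\tau,r)\le\tau^{-\theta}r^{\theta-1}$ and $|x'|^{\theta-1}\in L^{(p/5)'}_{\mathrm{loc}}$. So the second integral is $\lesssim\tau^{-\theta}\|g_2\|_{L^{p/5}}$, and $|x|^{-\theta}\in L^p_{\mathrm{loc}}$.

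The weights in \eqref{Lambda} are $O(\tau^{-1}d^{-1/2})$. Hence
\[
|\Lambda(F)|\lesssim\int\big(|x|^{-\frac52}g_1+|x|^{-\frac12}g_2\big)\dd x\lesssim\|g_1\|_{L^p}+\|g_2\|_{L^{p/5}},
\]
because $p'<6/5$ and $(p/5)'<6$. This proves \eqref{linear}.

For the pointwise bound, we return to \eqref{majorant} with $|x|<\tau$. By scaling, the two kernels multiplying $g_1$ have $L^{p'}_{x'}$-norm $O(\tau^{-3/p})$. If $p>15/2$, then $(p/5)'<3$, so the Newton potential of $g_2$ is bounded. The remaining term was bounded by $\tau^{-\theta}\lesssim\tau^{-3/p}$ above.

Finally, let $T=1$. The continuity of $\Lambda(F)$ follows from dominated convergence. Neither $I$ nor the indicator in \eqref{H} depends on $\beta$. On $\{\tau\ge\tau_0\}$, for any $\tau_0>0$, the kernel $H$ and the modes $\mathbf e$ are uniformly continuous in $\beta$. Thus, for each $x\ne0$, the function $(H-M)F(\cdot,x)$ is continuous in $\beta$, uniformly in time. The second integral in \eqref{majorant}, with $\tau=|x|$, is an $L^p$-majorant independent of $\beta$. Dominated convergence gives continuity in $\cX$.
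\end{proof}

\section{Probabilistic Strichartz estimates in reversed norms}\label{sec:prob}

Let $\cY_p=L^p(\R^3;C([0,2]))$. Let $W_n$ be the free wave with data $(\Pi_nf_1,\Pi_nf_2)$. The free evolution of $(f_1^\omega,f_2^\omega)$ and its truncations are
\[
f^\omega(t,x)=\sum_{k\ge0}X_kW_k(t,x),\qquad f^\omega_{<n}(t,x)=\sum_{k<n}X_kW_k(t,x).
\]

\begin{proposition}\label{prop:prob}
Let $4\le p<\infty$ and $s>1-3/p$. Then $f^\omega_{<n}\to f^\omega$ in $\cY_p$ almost surely, and for all $r\ge1$,
\[
\Big\|\sup_n\|f^\omega_{<n}\|_{\cY_p}\Big\|_{L^r_\omega}\lesssim\sqrt r\,\|(f_1,f_2)\|_{\cH^s}.
\]
Furthermore, $\|f^\omega\|_{L^r_\omega L^5_tL^{10}_x([0,2]\times\R^3)}\lesssim\sqrt r\,\|(f_1,f_2)\|_{\cH^{7/10}}$.
\end{proposition}

\begin{lemma}[Maximal estimate on an annulus]\label{lem:annulus}
Let $W_n^\sharp(x)=\sup_{0\le t\le2}\big(|W_n|+\jn^{-1}|\partial_tW_n|\big)(t,x)$. For $4\le p<\infty$,
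\[
\|W_n^\sharp\|_{L^p}\lesssim\jn^{1-\frac3p}\|(\Pi_nf_1,\Pi_nf_2)\|_{\cH^0}.
\]
\end{lemma}

\begin{proof}
Write $W_n$ in polar coordinates in frequency space. The time dependence enters only through $\cos t\nu$ and $\nu^{-1}\sin t\nu$ with $n\le\nu<n+1$. Therefore
\[
W_n^\sharp(x)\lesssim\sum_{j=1,2}\jn^{1-j}\int_n^{n+1}\Big|\int_{S^2}e^{i\nu x\cdot\theta}\widehat f_j(\nu\theta)\dd\theta\Big|\,\nu^2\dd\nu.
\]
By Minkowski's inequality, \eqref{ST}, and Cauchy--Schwarz, the $L^p$-norm of the $\nu$-integral is at most a constant times
\[
\int_n^{n+1}\nu^{2-\frac3p}\|\widehat f_j(\nu\,\cdot)\|_{L^2(S^2)}\dd\nu\lesssim\jn^{1-\frac3p}\|\Pi_nf_j\|_{L^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:prob}]
Choose $0<\sigma<\min(1,s-1+3/p)$ and $m>\max(2,1/\sigma)$. The Slobodeckij space $W^{\sigma,m}([0,2])$, with norm
\[
\|w\|_{L^m}+\big\||t-t'|^{-\sigma-\frac1m}(w(t)-w(t'))\big\|_{L^m_{t,t'}},
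\]
embeds into $C([0,2])$. Since $|W_n(t,x)-W_n(t',x)|\lesssim\min(1,\jn|t-t'|)W_n^\sharp(x)$, we have $\|W_n(\cdot,x)\|_{W^{\sigma,m}}\lesssim\jn^\sigma W_n^\sharp(x)$. Applying \eqref{khintchine} to both parts of the norm and using Lemma \ref{lem:annulus}, we get, for all $n_1<n_2$,
\[
\|f^\omega_{<n_2}-f^\omega_{<n_1}\|_{L^r_\omega\cY_p}\lesssim\sqrt r\,\Big(\sum_{k\ge n_1}\|(\Pi_kf_1,\Pi_kf_2)\|_{\cH^s}^2\Big)^{\frac12}.
\]
The norms $\|f^\omega_{<n_2}-f^\omega_{<n_1}\|_{\cY_p}$ form a submartingale in $n_2$. By Doob's inequality, the same bound holds with the supremum over $n_2$ inside the expectation. Taking $n_1=0$ gives the first estimate, and $n_1\to\infty$ gives almost sure convergence. The last estimate follows from \eqref{khintchine} and Lemma \ref{lem:annulus} with $p=10$, since $\|W_n\|_{L^5_tL^{10}_x}\lesssim\|W_n^\sharp\|_{L^{10}}$.
\end{proof}

\begin{remark}[Other perturbations]\label{rem:other}
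Section \ref{sec:nonlinear} derives \eqref{mainbound} from the smallness of the free wave in $\cY_p$ for one $p>6$. Here are two further cases in which this is available.

(a) By Lemma \ref{lem:annulus} and Cauchy--Schwarz, $\sum_n\|W_n\|_{\cY_p}\lesssim\|(f_1,f_2)\|_{\cH^\sigma}$ for $\sigma>\frac32-\frac3p$. This covers deterministic perturbations in $\cH^\sigma$ for every $\sigma>1$.

(b) The Wiener randomization \cite{BOP,LM} uses pieces $g$ with frequency support in a cube of unit scale centered at $k\in\mathbb Z^3$. Differentiating $e^{\pm it(|\nabla|-|k|)}g$ in time gives
\[
\sup_{0\le t\le2}|e^{\pm it|\nabla|}g|\le|g|+\int_0^2\big|(|\nabla|-|k|)e^{\pm it|\nabla|}g\big|\dd t.
\]
By Bernstein's inequality, the $L^p$-norm of the right side is $\lesssim\|g\|_{L^2}$. For bounded $k$, one treats $|\nabla|^{-1}\sin(t|\nabla|)=\int_0^t\cos(t'|\nabla|)\dd t'$ directly in the same way. So Lemma \ref{lem:annulus} holds without loss of derivatives, and the proof above gives the $\cY_p$-bound for all $s>0$ and $6<p<\infty$.
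\end{remark}

\section{The nonlinear problem}\label{sec:nonlinear}

Fix $6<p<\infty$ and $\alpha=\frac12-\frac3p$. Until the last subsection, $f$ is any free wave with
\begin{equation}\label{small}
\|f\|_{\cY_p}\le\varepsilon,
\end{equation}
where $\varepsilon>0$ is sufficiently small depending on $p$. We solve \eqref{nlw} with $u_\lin=S[u^{(1)}]+f=\kappa(1+t/2)+f$.

\subsection{The modified integral equation}
To compare different values of $T$, we rescale functions on $\cC(T,0)$ to $\cC(1,0)$ by $\widetilde\phi(t,x)=T^{1/2}\phi(Tt,Tx)$.

\begin{lemma}[Solution of the modified equation]\label{lem:contraction}
There is $C_1=C_1(p)$ such that, for $|a|\le\varepsilon^{1/2}$, equation \eqref{step1} has a unique solution with $\|\phi\|_\cX\le C_1\varepsilon$. It satisfies $\|F\|_\cN\lesssim\varepsilon$. Both $\widetilde\phi\in L^p_xL^\infty_t(\cC(1,0))$ and $\Lambda(F)$ depend continuously on $(a,f)\in\R^4\times\cY_p$.
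\end{lemma}

\begin{proof}
By \eqref{Ra} and \eqref{small}, we have $\|h\|_\cX+\|Vh\|_\cN\lesssim\varepsilon$. Let $\|\phi\|_\cX,\|\psi\|_\cX\le\rho\le1$ and $m=|\phi|+|\psi|$. Since $U\lesssim\tau^{-1/2}$, Young's inequality gives
\[
|N(\phi)-N(\psi)|\lesssim(\tau^{-\frac32}m+m^4)|\phi-\psi|\lesssim(\rho\tau^{-2}+\rho^{-3}m^4)|\phi-\psi|.
\]
By H\"older's inequality,
\begin{equation}\label{Nlip}
\|N(\phi)-N(\psi)\|_\cN\lesssim\rho\,\|\phi-\psi\|_\cX.
\end{equation}
In view of \eqref{linear}, the map $\phi\mapsto h+\cG(Vh+N(\phi))$ is a contraction on the ball of radius $C_1\varepsilon$, provided that $C_1$ is large and $\varepsilon$ is small. The bound on $F$ follows from \eqref{Nlip} with $\psi=0$.

By scaling, $\widetilde\phi$ solves \eqref{step1} with the parameters $(1,\beta)$ in place of $(T,\beta)$ and with $\widetilde h$ in place of $h$. This rescaling divides the first component of $\Lambda(F)$ by $T$ and leaves the others unchanged. The function $\widetilde h\in\cX$ is continuous in $(a,f)$. For the term $S[R_a]$ this follows from Kirchhoff's formula, and for $f$ from the density of continuous compactly supported functions in $\cY_p$. Since $|\partial_\beta\ell|\lesssim\tau$, the function $V\widetilde h+N(\psi)\in\cN$ is continuous in $(a,f)$ for fixed $\psi\in\cX$. By Proposition \ref{prop:linear}, the rescaled maps form a uniform contraction which is continuous in $(a,f)$ at each point. Hence the fixed point is continuous, and so is $\Lambda(F)$.
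\end{proof}

\subsection{On the blowup time and the Lorentz parameter}

\begin{lemma}[Choice of the parameters]\label{lem:choice}
For every $x_0\in\R^3$, there are $T,\beta$ with $|T-1|+|\beta|\lesssim\varepsilon$ and a solution $u$ in $\cC(T,x_0)$ such that
\[
\|u-U_{T,\beta,x_0}\|_{L^p_xL^\infty_t(\cC(T,x_0))}\lesssim\varepsilon.
\]
If $p>15/2$, then also $|u-U_{T,\beta,x_0}-f|\lesssim\varepsilon(T-t)^{-3/p}$ in $\cC(T,x_0)$.
\end{lemma}

\begin{proof}
The function $u^{(1)}$ and the condition \eqref{small} are invariant under spatial translations, so we may assume $x_0=0$. By Lemma \ref{lem:contraction} and \eqref{linear}, the map $a\mapsto-\frac2\kappa\Lambda(F)$ is continuous on $\{|a|\le\varepsilon^{1/2}\}$ and has size $O(\varepsilon)$. Brouwer's theorem gives a fixed point $a=O(\varepsilon)$. For this $a$, both \eqref{step1} and \eqref{step2} hold, so $u=U+\phi$ is a solution. The pointwise bound follows from $\phi-f=S[R_a]+\cG F$, \eqref{Ra}, and Proposition \ref{prop:linear}.
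\end{proof}

We next compare the parameters at two points. The deduction of H\"older regularity from a rate of convergence to the profile is in the spirit of \cite{Nou}.

\begin{lemma}[Comparison of two blowup points]\label{lem:two}
For $j=0,1$, let $|(T_j-1,\beta_j)|\le1/8$, $\cC_j=\cC(T_j,x_j)$, and $U_j=U_{T_j,\beta_j,x_j}$. Let $u_j$ be solutions in $\cC_j$ with the same data and with $\|u_j-U_j\|_{L^p_xL^\infty_t(\cC_j)}\le A$. Then $|T_0-T_1|\le|x_0-x_1|$. If $r>0$ and $|x_0-x_1|\le r\le1/10$, then
\begin{equation}\label{holder}
|\beta_0-\beta_1|\lesssim Ar^\alpha,\qquad|T_1-T_0-\beta_0\cdot(x_1-x_0)|\lesssim Ar^{1+\alpha}.
\end{equation}
In particular, $x_0=x_1$ implies $(T_0,\beta_0)=(T_1,\beta_1)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:comparison}, $u_0=u_1$ in $\cC_0\cap\cC_1$. If $T_1<T_0-|x_0-x_1|$, then the closure of $\cC_1$ is a compact subset of $\cC_0$. It follows that $u_1$, and hence $U_1$, lies in $L^6_xL^\infty_t(\cC_1)$. This is false, since $U_1^*(x)\sim|x-x_1|^{-1/2}$. By symmetry, the first claim follows.

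The cylinder $Q=\{|x-x_0|<r,\ 4r<T_0-t<5r\}$ is therefore contained in both cones. Write $U_j=\kappa\ell_j^{-1/2}$, where $\ell_j=\gamma_j(T_j-t+\beta_j\cdot(x-x_j))$. On $Q$ we have $\ell_j\sim r$, and thus
\[
\frac1{|Q|}\int_Q|\ell_0-\ell_1|\lesssim\frac{r^{3/2}}{|Q|}\int_Q\big(|u_0-U_0|+|u_1-U_1|\big)\lesssim Ar^{\frac32-\frac3p}=Ar^{1+\alpha}.
\]
The function $\ell_0-\ell_1$ is affine. So its gradient is $O(Ar^\alpha)$, and its value at the point $(T_1,x_1)$, which is at distance $O(r)$ from $Q$, is $O(Ar^{1+\alpha})$. Since $\nabla_{t,x}\ell_j=\gamma_j(-1,\beta_j)$ and $\ell_1(T_1,x_1)=0$, this is \eqref{holder}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $p>6$ and $1-3/p=\frac12+\alpha<s$. Let $\varepsilon=c'\delta$ with $c'>0$ small. By Proposition \ref{prop:prob}, there is an event of the stated probability on which $f^\omega$ and all $f^\omega_{<n}$ satisfy \eqref{small}, and $f^\omega_{<n}\to f^\omega$ in $\cY_p$. If $s\ge7/10$, we may also require that the norms of $f^\omega$ in $\cY_8$ and $L^5_tL^{10}_x([0,2]\times\R^3)$ be at most $\varepsilon$, because $1-3/8<7/10$. We work on this event.

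\emph{Construction and part (i).} For each $x_0$, Lemma \ref{lem:choice} provides parameters $(T(x_0),\beta(x_0))$ and a solution in $\cC(T(x_0),x_0)$. By Lemma \ref{lem:two}, the parameters are unique, $T$ is differentiable with $\nabla T=\beta$, and $\|T-1\|_{C^{1,\alpha}}\lesssim\varepsilon$. This is at most $\delta$ if $c'$ is small. Since $T$ is $1$-Lipschitz, the union of the cones is $\cD$. By Lemma \ref{lem:comparison}, the solutions combine to the unique solution $u$ in $\cD$.

The bound on $\phi=u-U_{x_0}$ in $L^p_xL^\infty_t$ is part of Lemma \ref{lem:choice}. With $\tau=T(x_0)-t$, H\"older's inequality gives
\[
\tau^{-\frac34}\|\phi(t)\|_{L^4(\{|x-x_0|<\tau\})}\lesssim\tau^{-\frac3p}\|\phi\|_{L^p_xL^\infty_t(\cC_{x_0})}.
\]
The right side is square integrable in time since $p>6$.

\emph{Part (ii).} Apply Lemma \ref{lem:choice} with the exponent $8$. Lemma \ref{lem:two}, with the exponent $\min(p,8)$, shows that this gives the same parameters and hence the same solution. Thus $|u-U_{x_0}-f^\omega|\lesssim\varepsilon\tau^{-3/8}$. The claim follows from
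\[
\|\tau^{-\frac38}\|_{L^5_tL^{10}_x(\cC_{x_0})}^5\lesssim\int_0^2\tau^{\frac32-\frac{15}8}\dd\tau<\infty.
\]

\emph{Part (iii).} If the data are radial, a rotation $O$ turns the solution in $\cC_0$ into a solution with the same data and the parameters $(T(0),O\beta(0))$. By Lemma \ref{lem:two}, $O\beta(0)=\beta(0)$ for all $O$, so $\beta(0)=0$.

\emph{Part (iv).} The construction applied to $f^\omega_{<n}$ gives $T_n$ and $u_n$. Fix $x_0$. By the continuity in Lemma \ref{lem:contraction}, every limit point of $(T_n(x_0)-1,\nabla T_n(x_0))$ solves \eqref{step2} for $f^\omega$. By Lemma \ref{lem:two}, it equals $(T(x_0)-1,\nabla T(x_0))$. Together with the uniform $C^{1,\alpha}$-bound, this gives $T_n\to T$ in $C^1_{\mathrm{loc}}$. Lemma \ref{lem:contraction} also gives convergence of the rescaled remainders $\widetilde\phi_n$ in $L^p_xL^\infty_t$. Undoing the rescaling, we obtain $u_n\to u$ in $L^p_{\mathrm{loc}}(\cC_{x_0})$, and hence in $L^p_{\mathrm{loc}}(\cD)$.

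It remains to see that $u_n$ is smooth. Restrict to a cone whose closure lies in the domain of $u_n$; there the free wave is bounded. Suppose that $u_n^*\in L^m$ with $1/m=1/6-b$ and $b>0$, as is the case for $m=p$. Then \eqref{newton} and Young's inequality give $u_n^*\in L^{m_1}$ with $1/m_1=\max(0,1/6-4b)$. After finitely many steps, $u_n$ is bounded. Bounded solutions with smooth data are smooth by the classical local theory; see \cite{Sogge}.
\end{proof}

\section{Optimality of the regularity conditions}\label{sec:sharp}

To prove Theorem \ref{thm:sharp}(i), we shift the Gaussians so as to add a nonnegative free wave with a large peak. By the comparison principle, the shifted and unshifted problems cannot both be solvable. There are many almost orthogonal shifts of this kind, so Lemma \ref{lem:antichain} shows that solvability is unlikely. In particular, no information on the solution before the peak is needed.

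\subsection{Radial building blocks}
Let $\psi\in C_c^\infty((-\frac12,\frac12))$ be even and nonnegative, with integral one. Set $\chi(t)=\int\psi(\nu)\cos(\nu t)\dd\nu$, so that $\chi(t)\ge\cos\frac12$ for $|t|\le1$. Define the free waves
\begin{equation}\label{Bn}
\begin{aligned}
B_n(t,x)&=\int\psi(\nu-n-\tfrac12)\cos(\nu t)\frac{\sin\nu|x|}{\nu|x|}\dd\nu\\
&=\frac1{2|x|}\int_{t-|x|}^{t+|x|}\chi(t')\cos\big((n+\tfrac12)t'\big)\dd t'.
\end{aligned}
\end{equation}
Their data are $(b_n,0)$, where $b_n$ is radial and $\Pi_nb_n=b_n$. Plancherel's theorem for the sine transform gives $\|b_n\|_{L^2}\lesssim\jn^{-1}$. Hence, for $g=\sum_nc_nb_n$ and $(f_1,f_2)=(\mu g,0)$,
\begin{equation}\label{gnorm}
\|g\|_{H^s}^2\lesssim\sum_nc_n^2\jn^{2s-2},\qquad f^\omega=\mu\sum_nc_nX_nB_n.
\end{equation}

\subsection{Nonnegative free waves}
Let $0<\epsilon<1$ and $K\ge1$, let $\lambda>4/\epsilon$ be an integer, and let $\theta\in[\epsilon/4,\epsilon/2]$. With $\varpi_k=\max(0,1-|k|/\lambda)$, the Fej\'er kernel $\Phi(t)=\sum_{k\in\mathbb Z}\varpi_ke^{ikt}$ is nonnegative, and $\Phi(t)\ge\lambda/2$ for $|t|\le1/\lambda$. The product formula for cosines gives
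\begin{gather*}
K\lambda^{-\frac12}\cos(t/2)\big(\Phi(t-\theta)+\Phi(t+\theta)\big)=\sum_{0\le n<\lambda}m_n(\theta)\cos\big((n+\tfrac12)t\big),\\
m_n(\theta):=2K\lambda^{-\frac12}\big(\varpi_n\cos n\theta+\varpi_{n+1}\cos(n+1)\theta\big).
\end{gather*}
Set $h_\theta=\sum_{n<\lambda}m_n(\theta)B_n$. By \eqref{Bn} and $\cos^2\frac12>\frac12$,
\begin{equation}\label{peak}
h_\theta\ge0\ \text{ in }\cC(\epsilon,0),\qquad h_\theta\ge\tfrac14K\lambda^{\frac12}\ \text{ in }\Gamma_\theta:=\{\theta\le t<\theta+\lambda^{-1}-|x|\}\subset\cC(\epsilon,0).
\end{equation}

\begin{lemma}\label{lem:exclusion}
There is an absolute constant $K_0$ such that, for $K\ge K_0$, no two solutions in $\cC(\epsilon,0)$ have free waves differing by a nonempty finite sum of functions $h_\theta$.
\end{lemma}

\begin{proof}
Otherwise, by Lemma \ref{lem:comparison} and \eqref{peak}, their difference $w\ge0$ satisfies $w\ge A+\frac1{16}I(w^5)$ in some $\Gamma_\theta$, where $A=K\lambda^{1/2}/4$. Define
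\[
Y_0=A,\qquad Y_{k+1}(t)=A+\frac1{16}\int_0^t(t-t')Y_k(t')^5\dd t'.
\]
The part of the past of a point of $\Gamma_\theta$ with $t\ge\theta$ lies in $\Gamma_\theta$. By induction, $w(t,x)\ge Y_k(t-\theta)$ almost everywhere in $\Gamma_\theta$. The $Y_k$ are nondecreasing in $t$. They converge to the solution of $Y''=Y^5/16$, $Y(0)=A$, $Y'(0)=0$, up to its blowup time $C_*A^{-2}$, where $C_*$ is an absolute constant. Hence $Y_k(t)\to\infty$ for $t\ge C_*A^{-2}$. If $K^2>16C_*$, then $C_*A^{-2}<\lambda^{-1}$, and $w$ is infinite on a set of positive measure. This is a contradiction.
\end{proof}

\subsection{Proof of the optimality theorem}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(i)]
Let $\lambda_j=2^{j^3}$ for $j\ge1$, and define $c_n>0$ by
\[
c_n^2=\sum_{j\colon\lambda_j>n}\frac1{j^2}\Big(\frac{n+1}{\lambda_j}\Big)^{\frac14}.
\]
Then $\sum_nc_n^2/(n+1)\lesssim\sum_jj^{-2}<\infty$. By \eqref{gnorm}, $g=\sum_nc_nb_n$ lies in $H^{1/2}$.

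Fix $\mu\ne0$, $0<\epsilon<1$, and $K\ge K_0$. In this proof, constants may depend on these three numbers but not on $j$. Take $\lambda=\lambda_j$ with $j$ large, let $\theta$ be uniformly distributed on $[\epsilon/4,\epsilon/2]$, and set
\[
v=v(\theta)=\big(m_n(\theta)/(\mu c_n)\big)_{0\le n<\lambda}\in\R^\lambda.
\]
Replacing $X$ by $X+v(\theta)$ adds $h_\theta$ to $f^\omega$, and also to $f^\omega_{<n}$ for every $n\ge\lambda$.

We estimate the quantity $\eta=\eta_j$ of Lemma \ref{lem:antichain}. For $n<\lambda$, we have $|m_n|\lesssim\lambda^{-1/2}$ and $c_n^{-2}\le j^2(\lambda/(n+1))^{1/4}$. Summing in $n$ gives $|v|^2\le Cj^2$. For fixed $\theta'$, the function $\theta\mapsto\langle v(\theta),v(\theta')\rangle$ is a cosine polynomial of degree less than $\lambda$. Its $k$-th coefficient is $O\big(j^2\lambda^{-1}(\lambda/(k+1))^{1/4}\big)$. By Parseval's identity, $\E|\langle v,v'\rangle|^2\lesssim j^4\lambda^{-1}$. Therefore
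\begin{equation}\label{eta}
\eta_j^2\le e^{Cj^2}\,\E|\langle v,v'\rangle|\lesssim e^{Cj^2}j^2\,2^{-j^3/2}\longrightarrow0\qquad(j\to\infty).
\end{equation}

For $n\ge\lambda_j$, let $\cA$ be the set of sequences $X$ for which $L_n>\epsilon$. This set depends only on $X_0,\dots,X_{n-1}$, and it is open by the continuous dependence of smooth solutions on their data. By Lemma \ref{lem:exclusion}, it satisfies the hypothesis of Lemma \ref{lem:antichain}. Thus
\[
\sup_{n\ge\lambda_j}\PP(L_n>\epsilon)\le\frac1{m+1}+m\eta_j.
\]
Letting first $j\to\infty$ and then $m\to\infty$ proves that $L_n\to0$ in probability.

For the second claim, let $R\ge1$. Let $\cA$ be the set of sequences with $\sum_nc_n^2X_n^2/(n+1)<\infty$ and $\|f^\omega\|_{L^6_xL^\infty_t(\cC(\epsilon,0))}\le R$. The first condition holds almost surely and ensures that $f^\omega$ is defined. By \eqref{peak}, every nonempty sum of functions $h_\theta$ has norm at least $cK$ in $L^6_xL^\infty_t(\cC(\epsilon,0))$, with an absolute constant $c>0$. Choose $K$ with $cK>2R$. Then Lemma \ref{lem:antichain} applies to $\cA$ for all large $j$, and \eqref{eta} gives $\PP(X\in\cA)=0$. Taking a union over integers $R$ and rational $\epsilon$, we see that almost surely $f^\omega\notin L^6_xL^\infty_t(\cC(\epsilon,0))$ for all $\epsilon>0$. On the other hand, if $u$ is a solution in $\cC(T,0)$, then
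\begin{equation}\label{recover}
f^\omega=u-\kappa(1+t/2)-I(u^5)
\end{equation}
belongs to this space for every $\epsilon<T$. So almost surely there is no solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(ii)]
Let $c_n=k\,2^{3k/10}$ if $n=2^k$, and $c_n=0$ otherwise. By \eqref{gnorm}, $g\in H^s$ for all $s<7/10$. Fix $0<\epsilon<1$ and $\mu\ne0$, and write $\|\cdot\|$ for the norm of $L^5_tL^{10}_x(\cC(\epsilon,0))$. By \eqref{Bn},
\[
B_n(t,x)=\chi(t)\cos\big((n+\tfrac12)t\big)+O(\jn|x|).
\]
Restricting to $|x|\le c/n$ with $c$ small gives $\|B_n\|\gtrsim_\epsilon n^{-3/10}$ for large $n$.

Let $n=2^k$ and condition on all Gaussians except $X_n$. The set of values of $X_n$ for which $\|f^\omega\|\le R$ has diameter at most $2R/(|\mu|c_n\|B_n\|)\lesssim_{\epsilon,\mu}R/k$. Letting $k\to\infty$, we obtain $\PP(\|f^\omega\|\le R)=0$. Hence, almost surely, $\|f^\omega\|=\infty$ for all $\epsilon$. If a solution $u$ had $\|u\|<\infty$, then \eqref{recover} and the Strichartz estimate would give $\|f^\omega\|<\infty$. This completes the proof.
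\end{proof}

\end{document}
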